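\documentclass[letterpaper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper,text={16cm,23cm},centering]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rmO}{\mathrm{O}}
\newcommand{\rmo}{\mathrm{o}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mmA}{\mathcal{A}}
\newcommand{\mmB}{\mathcal{B}}
\newcommand{\mmC}{\mathcal{C}}
\newcommand{\mmE}{\mathcal{E}}
\newcommand{\mmF}{\mathcal{F}}
\newcommand{\mmM}{\mathcal{M}}
\newcommand{\mmZ}{\mathcal{Z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\renewcommand{\leq}{\leqslant}
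\renewcommand{\geq}{\geqslant}

\title{Convex Disclinations in the Swift-Hohenberg Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the isotropic Swift-Hohenberg equation in the plane possesses, near onset, a stationary convex disclination. This is a point defect around which the normal to the stripes turns by $\pi$, so that the pattern cannot be oriented. The solution minimizes the energy under all compactly supported perturbations. Its far field consists of a half target joined to straight stripes, and its energy grows logarithmically, with a coefficient that is optimal among point defects of nonzero index. We also show that point defects of index other than $0$, $1/2$, or $1$ have at least linear energy growth, even in the presence of a localized inhomogeneity of arbitrary size. The proof pins the defect with a weak inhomogeneity and then removes the pinning. A sharp lower bound for the bending energy, applied at every dyadic scale, keeps the core bounded in this limit.
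\end{abstract}

\section{Introduction}

\subsection{Striped phases}

Convection rolls, smectic layers, and block copolymer lamellae have a preferred wavelength but no preferred direction. The standard model for such systems is the Swift-Hohenberg equation
\begin{equation}\label{SH}
u_t=-(\Delta+1)^2u+\mu(u-u^3),\qquad x\in\R^2,\quad \mu>0.
\end{equation}
Multiplying $u$ by $\sqrt\mu$ gives the more familiar nonlinearity $\mu u-u^3$. The equation is the gradient flow of an energy with density
\[
L(u)=\tfrac12(\Delta u+u)^2+\mu W(u),\qquad W(u)=\tfrac14u^4-\tfrac12u^2 .
\]
For small $\mu$, there are even periodic equilibria for a band of wavenumbers near $1$. We write $U$ for the one whose mean energy is stationary with respect to the wavenumber $k$,
\begin{equation}\label{zigzag}
U(s)=\sqrt{4/3}\,\cos(ks)+\rmO(\mu),\qquad \langle U''(U''+U)\rangle=0,
\end{equation}
where $\langle\cdot\rangle$ is the mean over the period $\ell=2\pi/k$. This wavenumber marks the onset of the zigzag instability \cite{Mielke}. We set $e_*=\langle L(U)\rangle$. By a \emph{stripe} we always mean an element of
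\[
\mmM=\{U(n\cdot x+s):\ |n|=1,\ s\in\R/\ell\Z\}.
\]
Since $(n,s)$ and $(-n,-s)$ describe the same stripe, the normal $n$ is determined only up to its sign.

\subsection{Inhomogeneities and point defects}

Observed stripes are deformed by impurities and by defects of their own. Jaramillo and Scheel \cite{JS} found the far-field response to a small impurity in the Ginzburg-Landau approximation, and proposed to study the isotropic equation
\begin{equation}\label{SHg}
0=-(\Delta+1)^2u+\mu(u-u^3)+g(x).
\end{equation}
Small, localized $g$ were treated in one dimension in \cite{JSW} and in dimensions two and three in \cite{SW}. In these results, the solution is a perturbation of a single family of parallel stripes.

The defects most characteristic of isotropic systems are not of this kind. We call a function $u$ with four bounded continuous derivatives a \emph{point defect} if
\[
\dist_{C^2(\overline{B_1})}\big(u(x+\cdot),\mmM\big)\to0\qquad\text{as }|x|\to\infty .
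\]
Along a large circle, the normal $\pm n$ of the nearest stripe turns by an angle $2\pi d$, and we refer to $d\in\frac12\Z$ as the \emph{index}. Dislocations have index $0$ and targets have index $1$. The indices $1/2$ and $-1/2$ belong to convex and concave \emph{disclinations}. Passot and Newell \cite{PN} identified these two as the elementary defects from which the others are composed. Near a disclination there is no single-valued phase, and stripes of all directions are present, so that no finite system of amplitude equations describes the pattern.

Disclinations have been studied extensively within the phase approximation of Cross and Newell \cite{CN,EINP,EV}. The closest rigorous result is due to Goldman, Merlet, Pegon, and Serfaty \cite{GMPS}. They show that the only singularities of zero-energy states of an unoriented Aviles-Giga functional are vortices and disclinations of index $1/2$, extending the oriented theory in \cite{JOP}; see \cite{Poenaru} for an earlier topological restriction on the index. For the Swift-Hohenberg equation itself, spatial dynamics gives radial patterns \cite{Scheel}, grain boundaries \cite{HSgb,SWgb}, and periodic arrays of dislocations in an anisotropic variant \cite{HSdis}. Lam and Scheel \cite{LS} recently computed disclinations in disks by continuation from local bifurcations, and record the existence of point defects on $\R^2$ as an open problem. We solve this problem for the convex disclination.

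\subsection{Main results}

Throughout, $\chi$ is a smooth even function with $0\leq\chi\leq1$, equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$. We measure the energy relative to stripes by
\[
\mmE(u;r)=\int\chi(|x|/r)\,\big(L(u)-e_*\big)\,\rmd x .
\]
Let $\Sigma=\{x_1\leq0,\ x_2=0\}$ and $d_\Sigma(x)=\dist(x,\Sigma)$. The level lines of $d_\Sigma$ are half circles in $x_1>0$, continued by parallel half-lines in $x_1<0$. The constant $K=K(\mu)>0$ below is the bending modulus of the stripes, defined by the periodic problem \eqref{cell}.

\begin{thm}\label{Main1}
There is $\mu_0>0$ such that, for every $0<\mu<\mu_0$, equation \eqref{SH} has a smooth stationary solution $u$, bounded with all its derivatives, with the following properties.
\begin{enumerate}
\item The solution is a point defect of index $1/2$. Moreover, there are $r_0>0$ and a smooth real function $\Phi$ on $\{|x|>r_0\}\setminus\Sigma$ such that
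\[
u(x)-U(\Phi(x))\to0,\qquad \nabla\Phi(x)-\nabla d_\Sigma(x)\to0,
\]
uniformly as $|x|\to\infty$.
\item It minimizes the energy: $\int\big(L(u+v)-L(u)\big)\geq0$ for all $v\in C_0^\infty(\R^2)$.
\item Its energy satisfies $\mmE(u;r)=\frac{\pi K}{2}\log r+\rmO(1)$ as $r\to\infty$.
\end{enumerate}
\end{thm}

The second result shows that no topologically nontrivial point defect is cheaper.

\begin{thm}\label{Main2}
Let $0<\mu<\mu_0$, and let $u$ be a point defect of index $d$ that solves \eqref{SHg} for some $g\in L^2(\R^2)$.
\begin{enumerate}
\item If $d\in\{\frac12,1\}$, then $\mmE(u;r)\geq\pi Kd\log r-C$ for some $C$ and all $r\geq1$.
\item If $d\notin\{0,\frac12,1\}$, then $\liminf_{r\to\infty}\mmE(u;r)/r>0$.
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}
\item The linearization of \eqref{SH} at the disclination is self-adjoint, and it is nonpositive by minimality. The disclination is therefore spectrally stable. No symmetry is imposed on the solution or on its perturbations.
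\item Theorem \ref{Main2} agrees with the observation that concave disclinations come with walls attached \cite{PN,EINP}. No localized impurity can reduce their energy to sublinear growth. We do not prove that concave disclinations exist, nor do we address uniqueness or nonlinear stability of the convex one.
\item Smallness of $\mu$ is used only to construct the stripes and the energy density of Proposition \ref{calib}. Everything else is done at fixed $\mu$, and gives no description of the core.
\end{enumerate}
\end{rem}

The paper is organized as follows. Section \ref{s:prelim} introduces a nonnegative energy density and a local phase. Section \ref{s:outline} describes the strategy and states the key lower bound. We compute the cost of bending in Section \ref{s:bend}, and relate it to the index in Section \ref{s:director}. The main results are proved in Section \ref{s:main}, and the energy density is constructed in the appendix.

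\section{Energy densities and the local phase}\label{s:prelim}

We collect here the tools that turn an energy bound into information on the geometry of the pattern. We write $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$, and $B_r(a)$ for disks, with $B_r=B_r(0)$.

\subsection{A nonnegative energy density}

Let $A=U(0)=\max U$. Every smooth, even, $\ell$-periodic function of $s$ is a smooth function of $U(s)$, by Whitney's theorem on even functions \cite{Whitney}. In particular, $\frac12U'^2=q_*(U)$ and $U''=q_*'(U)$ for a smooth function $q_*$. We extend $q_*$ to $\R$ as in the appendix, so that $q_*<0$ outside $[-A,A]$. For a function $u$ on the plane, we set $q=\frac12|\nabla u|^2$ and
\[
z=q-q_*(u),\qquad \omega=\Delta u-q_*'(u),\qquad y=\Delta u\,\nabla u-\nabla^2u\,\nabla u,\qquad \xi=(z,\omega,y).
\]
These quantities vanish on stripes. Direct differentiation gives, for any smooth $f$,
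\begin{equation}\label{ident}
\nabla z=\omega\nabla u-y,\qquad \dv\big(f(u)\,\nabla^\perp u\otimes\nabla^\perp u\big)=-f(u)\,y .
\end{equation}

\begin{prop}\label{calib}
For small $\mu>0$ there are smooth functions $F(u,q)$ and $P(u,q)$ such that
\[
e=e(u):=L(u)-e_*-\dv\mmF,\qquad \mmF=F\,\nabla u+P\,y,
\]
is a smooth, nonnegative function of $(u,\nabla u,\nabla^2u)$ with the following properties.
\begin{enumerate}
\item For smooth $u_0$ and $v\in H^2_0(B_R)$, we have $\int_{B_R}\big(e(u_0+v)-e(u_0)\big)=\int_{B_R}\big(L(u_0+v)-L(u_0)\big)$.
\item On bounded sets of $(u,\nabla u)$, we have $C^{-1}|\xi|^2\leq e\leq C|\xi|^2$ and $F=F_*(u)+\rmO(|z|)$ for a smooth function $F_*$.
\item There are positive definite quadratic forms $Q_s$ on $\R^3$, smooth and $\ell$-periodic in $s$, with $Q_{-s}(\xi_1,\xi_2,-\xi_3)=Q_s(\xi_1,\xi_2,\xi_3)$, for which the following holds. If $|n|=1$ and $|u-U(s)|+|\nabla u-U'(s)n|+|\xi|\leq\delta\leq1$, then
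\[
e\geq\tfrac12Q_s(z,\omega,y\cdot n)-C\delta^3 .
\]
If in addition $y$ is parallel to $n$, then $e=\frac12Q_s(z,\omega,y\cdot n)+\rmO(\delta^3)$.
\end{enumerate}
\end{prop}

The proof is given in the appendix. Completing squares with null Lagrangians is familiar from the energy of folds \cite{JK}, and was recently used for lamellae with sharp interfaces \cite{calibration}. The quantity $z$ plays the role of Modica's $P$-function \cite{Modica}.

From now on, $\mu$ is fixed and all functions $u$ satisfy $\|u\|_{C^4(\R^2)}\leq C_0$ for some fixed $C_0$. Constants may depend on $\mu$ and $C_0$.

\begin{lem}\label{zeroset}
If $e(u)\equiv0$, then $u\in\mmM$. For any $u$ and $r\geq1$,
\begin{equation}\label{compare}
\int_{B_r}e-C\leq\mmE(u;r)\leq\int_{B_{2r}}e+C .
\end{equation}
\end{lem}

\begin{proof}
If $\xi\equiv0$, then $u$ is not constant, since $q_*$ and $q_*'$ have no common zero. Near a point where $\nabla u\neq0$, we have $|u|<A$ and may write $u=U(\theta)$. Then $z=0$ gives $|\nabla\theta|=1$, and $\omega=0$ gives $\Delta\theta=0$, so that $\theta$ is affine. Unique continuation for $\Delta u=q_*'(u)$ shows that $u$ is a stripe.

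Next, let $\chi_r=\chi(|x|/r)$, so that $\mmE=\int\chi_re-\int\nabla\chi_r\cdot\mmF$. We have $\mmF=F_*(u)\nabla u+\rmO(\sqrt e)$. The first term is the gradient of a bounded function and contributes $\rmO(1)$, after one more integration by parts. Since $|\nabla\chi_r|^2\leq Cr^{-2}\min(\chi_r,1-\chi_r)$, the second contributes at most $\int\min(\chi_r,1-\chi_r)e+C$.
\end{proof}

\subsection{The local phase}

Given $u$, we define $g$ as the residual in \eqref{SHg}, and set
\[
\hat e=e+g^2,\qquad D(x)^2=\int\rme^{-|x-x'|}\,\hat e(x')\,\rmd x' .
\]
The function $D$ is bounded, and
\begin{equation}\label{Dprop}
|\nabla D|\leq\tfrac12D,\qquad \int_{B_r(a)}D^2\leq2\pi\int_{B_{2r}(a)}\hat e+C .
\end{equation}
On any disk, $\mmM$ is a compact embedded surface in $L^2$, by analyticity of $U$. Consequently, the distances between two stripes in $L^2(B_1(a))$ and in $C^j(\overline{B_R})$ are comparable, with constants depending on $|a|$, $j$, and $R$.

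\begin{lem}\label{rigid}
Let $\bar u$ be a stripe nearest to $u(x+\cdot)$ in $L^2(B_1)$. Then $\|u(x+\cdot)-\bar u\|_{C^2(\overline{B_1})}\leq CD(x)$. In particular, $|\xi|\leq CD$ and $e\leq CD^2$.
\end{lem}

\begin{proof}
Let $\rho(x)$ be the distance from $u(x+\cdot)$ to $\mmM$ in $L^2(B_1)$. We first show that $\rho\leq CD$. Otherwise, there are $u_j$ and $x_j$ with $\rho_j(x_j)>jD_j(x_j)$. Choose a point where the bounded function $\rho_j(x)\rme^{-|x-x_j|/2}$ is at least half its supremum, and move this point to the origin. With $\delta_j=\rho_j(0)>0$, we obtain
\[
\rho_j(x)\leq2\delta_j\rme^{|x|/2},\qquad D_j(0)\leq2\delta_j/j .
\]
Limits of $u_j$ in $C^3_{\rm loc}$ have $e\equiv0$, so that $\delta_j\to0$ by Lemma \ref{zeroset}. After a rotation, a nearest stripe at the origin is $U(x_1+s_j)$, and we may assume that $s_j$ converges.

Comparing nearest stripes along chains of overlapping disks, we see that $v_j=(u_j-U(x_1+s_j))/\delta_j$ is bounded in $L^2_{\rm loc}$. It solves a linear elliptic equation with principal part $(\Delta+1)^2$, a bounded potential, and right-hand side $g_j/\delta_j\to0$ in $L^2_{\rm loc}$. Hence $v_j$ is bounded in $H^4_{\rm loc}$, and a subsequence converges in $C^2_{\rm loc}$ to some $v$. This limit has norm $1$ in $L^2(B_1)$ and is orthogonal there to the tangent vectors $U'$ and $x_2U'$ of $\mmM$.

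On the other hand, $\xi(u_j)/\delta_j\to0$ in $L^2_{\rm loc}$. Linearizing $z$ and the first component of $y$, we find
\[
U'\partial_1v-U''v=0,\qquad U'\partial_2^2v=0 .
\]
Thus $v=(c_1+c_2x_2)U'$ between consecutive zeros of $U'$. These zeros are simple and $v\in C^1$, so the constants are the same in all strips. This is a contradiction.

Knowing that $\rho\leq CD$, the same chain argument bounds $u(x+\cdot)-\bar u$ in $L^2(B_2)$ by $CD(x)$. The interior $H^4$-estimate and $H^4\subset C^2$ conclude the proof.
\end{proof}

Fix $\delta_0>0$ small and let $\Omega=\{D<3\delta_0\}$. The nearest point projection onto $\mmM$ is smooth in a neighborhood of $\mmM$ in $L^2(B_1)$. For $x\in\Omega$, the nearest stripe to $u(x+\cdot)$ can therefore be written as $x'\mapsto U(\hat n(x)\cdot x'+\theta(x))$, with a pair $(\hat n,\theta)$ that is locally of class $C^4$ and unique up to a common sign. We call $\theta\in\R/\ell\Z$ the \emph{phase}, and set
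\[
m=\nabla\theta,\qquad n=m/|m|=(\cos\beta,\sin\beta).
\]
The angle $\beta$ is globally defined on $\Omega$ modulo $\pi$. The quantities $\theta$, $m$, and $n$ change sign together. Unless we fix a branch, our integrands will not depend on this sign.

\begin{lem}\label{phase}
On $\Omega$, we have
\[
|m-\hat n|+\big||m|-1\big|+|\nabla m|+|\nabla\beta|+|u-U(\theta)|+|\nabla u-U'(\theta)n|\leq CD .
\]
If $f$ is Lipschitz, compactly supported in $\Omega$, and changes sign with $n$, then
\begin{equation}\label{straight}
\Big|\int f\,n\cdot\nabla\beta\Big|\leq C\int D\,|\nabla f| .
\end{equation}
\end{lem}

\begin{proof}
The phase of a stripe is affine, with gradient equal to its normal. By the chain rule, the first two derivatives of $\theta$ at $x$ differ from those of the phase of the nearest stripe by at most $C\|u(x+\cdot)-\bar u\|_{H^2(B_1)}$. Lemma \ref{rigid} gives the first claim. Since $\curl m=0$, we have $n\cdot\nabla\beta=\curl n=\curl\big((1-|m|)n\big)$, and \eqref{straight} follows on integrating by parts.
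\end{proof}

\subsection{Vorticity}

We call $\{D\geq\delta_0\}$ the \emph{defect set}, and define a cutoff function and a vorticity by
\[
\zeta=\chi(D/\delta_0),\qquad J\,\rmd x=\rmd\zeta\wedge\rmd\beta=\rmd(\zeta\,\rmd\beta).
\]
The functions $\nabla\zeta$ and $J$ are supported in the defect set, so that
\begin{equation}\label{zeta}
|\nabla\zeta|+|J|\leq C\min(D,D^2).
\end{equation}
If the boundary of a disk $B$ avoids the defect set, then $\int_BJ=2\pi d_B$, where $d_B\in\frac12\Z$ is the index along $\partial B$. We will use the ball construction of Jerrard \cite{Jerrard} and Sandier \cite{Sandier} in the following form; see \cite[Chapter 4]{SS}.

\begin{prop}\label{balls}
Let $E$ be a finite union of closed disks whose radii sum to $\rho_0$, and let $\rho_1>\rho_0$. Then $E$ is covered by finitely many disjoint closed disks whose radii sum to $\rho_1$, such that for each of these disks $B$ and each $C^1$ map $v:B\setminus\operatorname{int}E\to S^1$,
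\[
\int_{B\setminus E}|\nabla v|^2\geq2\pi\,|\deg(v,\partial B)|\,\log(\rho_1/\rho_0).
\]
\end{prop}

\section{Outline of proof}\label{s:outline}

Gluing a half target to straight stripes, we obtain a function $u_0$ with energy $c_0\log R+\rmO(1)$ in $B_R$, where
\[
c_0=\pi K/2 .
\]
We minimize the energy in $B_R$ with the additional term $\frac\eps2(u-u_0)^2$, $\eps=R^{-1/2}$. This term acts as a weak inhomogeneity that imposes the disclination at scale $R$. The difficulty is the limit $R\to\infty$. An energy of size $\log R$ allows for an unbounded number of dislocations, and the disclination could dissolve into a growing cloud of defects. To exclude this, we show that the far field already uses all of the available energy, up to a constant.

We measure the index near a point $a$ by a weighted integral of the vorticity. Let
\[
\gamma(s)=\frac1\pi\int_0^\pi\chi(s\sin b)\,\rmd b,\qquad \eta_r(t)=\min\{1,\max\{0,\log_2(r/t)\}\}.
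\]
The function $\gamma$ is Lipschitz, equals $1$ on $[0,1]$, and satisfies $0\leq\gamma(s)\leq\min(1,C/s)$. We define
\[
I(a,r,\sigma)=\frac1{2\pi}\int\eta_r(|x-a|)\,\gamma(|x-a|/\sigma)\,J\,\rmd x,\qquad I(a,r)=I(a,r,r^{3/4}).
\]
We also introduce the part of a dyadic annulus where the stripes are gently bent and their normals point nearly toward $a$,
\[
S(a,r)=\big\{x:\ \tfrac r2+r^{7/8}<|x-a|<r-r^{7/8},\quad D(x)\leq r^{-7/8},\quad |(x-a)\cdot n^\perp|\leq2r^{3/4}\big\}.
\]

\begin{thm}\label{key}
There are $C$ and $r_1$ such that, for all $u$, $a\in\R^2$, and $r\geq r_1$,
\[
\int_{S(a,r)}e\ \geq\ \pi K\,I(a,r)\log2-C\,r^{-1/16}\Big(1+\int_{B_r(a)}D^2\Big).
\]
\end{thm}

For $I=1/2$, the leading term is exactly the energy of $u_0$ in the annulus. When the energy is logarithmic, the errors are summable over dyadic radii. Lemma \ref{center} will show that a center with index about $1/2$ at scale $2r$ can be refined to one at scale $r$, provided the energy at that scale is $\rmO(\log r)$. The lower bounds on the larger annuli supply this hypothesis. We can thus descend from scale $R$ to a fixed scale, and pass to the limit around the last center.

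\section{The bending energy}\label{s:bend}

In this section we define $K$, construct $u_0$, and bound the energy from below in terms of the curvature $n^\perp\cdot\nabla\beta$ of the stripes. We use polar coordinates $(t,\varphi)$.

For a radial function $U(t)+V(t)/t$ with $\ell$-periodic $V$, the vector $y$ is radial and
\begin{equation}\label{radial}
(z,\omega,y\cdot x/t)=t^{-1}\xi[V](t)+\rmO(t^{-2}),\qquad \xi[V]=\big(U'V'-U''V,\ V''-q_*''(U)V+U',\ U'^2\big).
\end{equation}
We therefore define
\begin{equation}\label{cell}
K=\min\big\{\langle Q_s(\xi[V](s))\rangle:\ V\in H^2(\R/\ell\Z)\big\}.
\end{equation}
The linear part of $V\mapsto\xi[V]$ has closed range in $L^2$, since its second component is elliptic. Hence the minimum is attained, and it is positive because $U'^2\not\equiv0$. The functional is convex and invariant under $V(s)\mapsto-V(-s)$, so there is an odd minimizer $V$. It solves a regular fourth-order equation and is smooth. We write $\xi_*=\xi[V]$, and let $\lambda(s)\in\R^3$ be the gradient of $\frac12Q_s$ at $\xi_*(s)$. Then $\lambda_1$ and $\lambda_2$ are odd, and $\lambda_3$ is even.

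\begin{lem}\label{dual}
There are smooth, even, periodic functions $\alpha$ and $\kappa$ such that
\[
\lambda=(\alpha',\ \alpha U',\ \kappa-\alpha),\qquad \langle\kappa U'^2\rangle=K .
\]
\end{lem}

\begin{proof}
Since $\lambda_2$ vanishes at $0$ and $\ell/2$, the function $\alpha=\lambda_2/U'$ is smooth and even. For periodic $v$, we have $(U'v'-U''v)'=U'(v''-q_*''(U)v)$. The Euler-Lagrange equation therefore reads $\langle(\lambda_1-\alpha')(U'v'-U''v)\rangle=0$. Taking $v=fU'$ with arbitrary periodic $f$ shows that $(\lambda_1-\alpha')U'^2$ is constant, hence zero. Set $\kappa=\alpha+\lambda_3$. The components of $\xi_*$ satisfy $\xi_{*,1}'=U'\xi_{*,2}-\xi_{*,3}$, so that $K=\langle\lambda\cdot\xi_*\rangle=\langle(\alpha\xi_{*,1})'+\kappa U'^2\rangle$.
\end{proof}

Our reference pattern is
\[
u_0=U(x_2)+\mathbf 1_{\{x_1>0\}}\big(1-\chi(x_1)\big)\big(U(t)+V(t)/t-U(x_2)\big).
\]
It is smooth, and all its derivatives are bounded.

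\begin{lem}\label{upper}
We have $\int_{B_R}e(u_0)=c_0\log R+\rmO(1)$ for $R\geq1$.
\end{lem}

\begin{proof}
The density vanishes for $x_1\leq1$. In the strip $1\leq x_1\leq2$, the difference $u_0-U(x_2)$ is $\rmO(1/t)$ together with its derivatives, so that $e=\rmO(t^{-2})$ is integrable there. For $x_1\geq2$, \eqref{radial} and Proposition \ref{calib} give $e=\frac12t^{-2}Q_t(\xi_*(t))+\rmO(t^{-3})$. The periodic function $Q_t(\xi_*(t))$ has mean $K$, and the claim follows by integration in polar coordinates.
\end{proof}

We obtain the matching lower bound by duality.

\begin{prop}\label{bend}
Let $X=\tau n$ be a Lipschitz vector field with compact support in $\Omega$, and define
\[
\mmZ=\tau\,\lambda(\theta)\cdot(z,\omega,y\cdot n)-\tfrac12\tau^2Q_\theta(\xi_*(\theta)).
\]
Then $e\geq\mmZ-CD^3$ and $|\mmZ|\leq C(|X|D+|X|^2)$ on $\Omega$, and
\[
\Big|\int\mmZ-K\int\big(\tau\,n^\perp\cdot\nabla\beta-\tfrac12\tau^2\big)\Big|\leq C\int(D+|X|)\big(|\nabla X|+|X|D\big).
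\]
\end{prop}

\begin{proof}
The pointwise bounds follow from Proposition \ref{calib}, Lemmas \ref{rigid} and \ref{phase}, and the convexity of $Q_s$. We write $\simeq$ for equality up to the error allowed in the last claim, and note that $|\nabla\tau|\leq|\nabla X|$.

Write $\kappa(s)=\tilde\kappa(U(s))$ with $\tilde\kappa$ smooth on $\R$. Lemma \ref{dual} and the first identity in \eqref{ident} give
\[
\tau\,\lambda(\theta)\cdot(z,\omega,y\cdot n)=X\cdot\nabla(\alpha(\theta)z)+\tilde\kappa(u)\,y\cdot X+\rmO(|X|D^2).
\]
Integrating by parts, we find $\int X\cdot\nabla(\alpha z)\simeq0$. By the second identity in \eqref{ident},
\[
\int\tilde\kappa(u)\,y\cdot X=\int\tilde\kappa(u)\,\nabla^\perp u\cdot(\nabla^\perp u\cdot\nabla)X\simeq\int(\kappa U'^2)(\theta)\,\tau\,n^\perp\cdot\nabla\beta .
\]
It remains to replace the even periodic functions $\kappa U'^2$ and $Q_s(\xi_*(s))$ by their common mean $K$. An even periodic function with mean zero is the derivative of an odd periodic function $f$, and $f'(\theta)n=\nabla(f(\theta))+\rmO(D)$. The product $\tau f(\theta)$ is single-valued and $\dv\nabla^\perp\beta=0$. Therefore
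\begin{align*}
\int f'(\theta)\,\tau\,n^\perp\cdot\nabla\beta&\simeq\int\tau\,\nabla^\perp(f(\theta))\cdot\nabla\beta=-\int f(\theta)\,\nabla^\perp\tau\cdot\nabla\beta\simeq0,\\
\int f'(\theta)\,\tau^2&\simeq\int\tau X\cdot\nabla(f(\theta))=-\int f(\theta)\dv(\tau X)\simeq0 .\qedhere
\end{align*}
\end{proof}

\section{The director field}\label{s:director}

By \eqref{straight}, the direction $n$ is nearly constant along its own integral lines. We use this to show that a cluster of defects of index $d$ emits a fan of normal lines of total angle $2\pi d$. The argument is a quantitative version of the entropy and kinetic arguments in \cite{JOP,GMPS}.

The normal line through $x$ has distance $|p|$ from the origin, where
\[
p=x\cdot n^\perp=t\sin(\varphi-\beta).
\]
With $\psi=\chi(p/\sigma)$, we set
\[
\mmA=\int_{B_r\setminus B_{r/2}}\frac{\zeta\psi}{t^2}\,\rmd x,\qquad \mmB=\int_{B_r\setminus B_{r/2}}\frac{\zeta\psi\,\partial_\varphi\beta}{t^2}\,\rmd x .
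\]
Thus $\mmA/\log2\in[0,2\pi]$ is the average angle occupied by the fan.

\begin{lem}\label{flux}
Let $1\leq\sigma\leq r$, $M=1+\int_{B_r}D^2$, and $M'=1+\sup_{r/2<t<r}|\int_{B_t}J|\leq CM$. Both $\mmA$ and $\mmB$ are equal to
\[
2\pi\log2\cdot I(0,r,\sigma)+\rmO\Big(\frac{rM}{\sigma^2}+\frac{\sigma M'}{r}\Big).
\]
In particular, $I(0,r,\sigma)$ lies in $[0,1]$ up to an error of this size.
\end{lem}

\begin{proof}
We have $\rmd p=n^\perp\cdot\rmd x-(x\cdot n)\,\rmd\beta$, and hence $\rmd p\wedge\rmd\beta=-n\cdot\nabla\beta\,\rmd x$. Stokes' theorem for the compactly supported form $\eta_r\zeta\psi\,\rmd\beta$ gives
\[
\frac{\mmB}{\log2}=\int\eta_r\psi J-\int f\,n\cdot\nabla\beta,\qquad f=\eta_r\zeta\,\chi'(p/\sigma)/\sigma .
\]
The function $f$ changes sign with $n$, and $|\nabla f|\leq C\sigma^{-2}(1+rD)$. By \eqref{straight} and the Cauchy-Schwarz inequality, the last integral is $\rmO(rM/\sigma^2)$.

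Next, we replace $\psi$ by its average $\gamma=\gamma(t/\sigma)$ over $\beta$. The function
\[
\Xi=\int_0^{\beta-\varphi}\big(\chi(t\sin b/\sigma)-\gamma(t/\sigma)\big)\,\rmd b
\]
is single-valued and bounded on $\Omega$, and vanishes for $t\leq\sigma$. It satisfies
\[
(\psi-\gamma)\,\rmd\beta=\rmd\Xi+\rmO(1/\sigma),\qquad (\psi-\gamma)\,\partial_\varphi(\beta-\varphi)=\partial_\varphi\Xi .
\]
Using the first relation, an integration by parts, and \eqref{zeta}, we find
\[
\Big|\int\eta_r(\psi-\gamma)J\Big|\leq\Big|\int\Xi\,\rmd\eta_r\wedge\rmd\zeta\Big|+\frac C\sigma\int_{B_r}|\nabla\zeta|\leq\frac{CM}\sigma .
\]
This proves the claim for $\mmB$. The second relation gives, on the circle of radius $t$,
\[
\int\zeta\psi\,(\partial_\varphi\beta-1)\,\rmd\varphi=\gamma(t/\sigma)\Big(\int_{B_t}J-\int\zeta\,\rmd\varphi\Big)-\int\Xi\,\partial_\varphi\zeta\,\rmd\varphi .
\]
Integrating against $\rmd t/t$, we obtain $|\mmB-\mmA|\leq C(\sigma M'+M)/r$.
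\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
We may take $a=0$. Let $\sigma=r^{3/4}$, and let $M$ be as in Lemma \ref{flux}. Choose a radial cutoff $\tilde\eta$ that vanishes unless $r/2+r^{7/8}<t<r-r^{7/8}$, equals $1$ for $r/2+2r^{7/8}<t<r-2r^{7/8}$, and satisfies $|\nabla\tilde\eta|\leq Cr^{-7/8}$. We apply Proposition \ref{bend} with
\[
\tau=\tilde\eta\,\zeta\,\psi\,\frac{x\cdot n}{t^2},\qquad |X|\leq\frac Cr,\qquad |\nabla X|\leq\frac C\sigma\Big(\frac1r+D\Big).
\]
The error term there is $\rmO(M/\sigma)$. On $S=S(0,r)$, we have $D^3\leq r^{-7/8}D^2$. At points outside $S$ where $\tau\neq0$, we have $D>r^{-7/8}$, and hence $|\mmZ|\leq Cr^{-1/8}D^2$. It follows that
\[
\int_Se\geq K\int\big(\tau\,n^\perp\cdot\nabla\beta-\tfrac12\tau^2\big)-CMr^{-1/8}.
\]
Now $\int\tau^2\leq\mmA$, and $\partial_\varphi\beta=(x\cdot n)\,n^\perp\cdot\nabla\beta-p\,n\cdot\nabla\beta$. The term with $p$ contributes $\rmO(\sqrt M\sigma/r)$, since $|p|\leq2\sigma$ on the support of $\psi$. The part of the annulus where $\tilde\eta\neq1$ has area $\rmO(r^{15/8})$ and contributes $\rmO(\sqrt Mr^{-1/16})$. Therefore
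\[
\int_Se\geq K\big(\mmB-\tfrac12\mmA\big)-CMr^{-1/16},
\]
and Lemma \ref{flux} concludes the proof.
\end{proof}

The next lemma uses the fact that, at logarithmic energy, clusters of defects cannot have negative index.

\begin{lem}\label{center}
For every $\Lambda>0$ there is $r_2$ such that the following holds for $r\geq r_2$. If
\[
\int_{B_{4r}(a)}D^2\leq\Lambda\log r\qquad\text{and}\qquad I(a,2r)\geq\tfrac14,
\]
then there is $a'$ with $|a'-a|\leq r^{4/5}$ and $I(a',r)\geq\frac12-r^{-1/12}$.
\end{lem}

\begin{proof}
Take $a=0$, and let constants depend on $\Lambda$. By \eqref{Dprop}, every unit disk centered in the defect set carries a fixed positive amount of $\int D^2$. The defect set in $B_{7r/2}$ is therefore covered by the interiors of $\rmO(\log r)$ disks of radius $2$. We apply Proposition \ref{balls} with $\rho_1=\sqrt r$ and $v=\rme^{2\rmi\beta}$, and keep the disks $B$ that meet $B_{3r}$. Since $|\nabla v|\leq CD$, their indices satisfy $\sum|d_B|\leq C$. Writing $a_B$ for the centers and using $\int_{B_{4r}}|J|\leq C\log r$, we obtain
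\begin{equation}\label{atoms}
\frac1{2\pi}\int fJ=\sum_Bd_Bf(a_B)+\rmO\big(\sqrt r\log r\,\|\nabla f\|_\infty\big)
\end{equation}
for Lipschitz functions $f$ supported in $\overline{B_{3r}}$.

The number of centers with $d_B\neq0$ is bounded. For large $r$, we can therefore find $\sigma\in[r^{0.6},r^{0.65}]$ such that none of their mutual distances lies in $[\sigma,\sigma\log r]$. Having distance less than $\sigma$ is then an equivalence relation on these centers. For each class that meets $B_{2r}$, choose a representative $a_i\in B_{2r}$, and let $d_i\in\frac12\Z$ be the total index of the class. By \eqref{atoms} and the decay of $\gamma$, we have $I(a_i,r,\sigma)=d_i+\rmo(1)$ as $r\to\infty$. The error in Lemma \ref{flux} is also $\rmo(1)$ for this $\sigma$. Hence $d_i\in\{0,\frac12,1\}$ for large $r$. For $f$ supported in $\overline{B_{2r}}$, we now have
\[
\frac1{2\pi}\int fJ=\sum_id_if(a_i)+\rmO\big(r^{0.65}\|\nabla f\|_\infty\big),
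\]
with a bounded number of nonnegative weights $d_i$.

The test functions in $I(0,2r)$ and $I(a',r)$ are nonnegative and have gradient $\rmO(r^{-3/4})$. From $I(0,2r)\geq\frac14$ and the decay of $\gamma$, we see that some $a_i$ with $d_i\geq\frac12$ satisfies $|a_i|\leq Cr^{3/4}$. For $a'=a_i$, we obtain $I(a',r)\geq\frac12-Cr^{-1/10}$.
\end{proof}

\section{Far-field asymptotics and proof of the main results}\label{s:main}

We first prove the lower bounds, then construct the disclination, and finally identify its far field. In this section, $r_j=2^j$ for large integers $j$.

\subsection{Lower bounds}

\begin{proof}[Proof of Theorem \ref{Main2}]
Since $e\to0$ at infinity and $g\in L^2$, we have $D\to0$ at infinity. The defect set is thus bounded, and $\int J=2\pi d$. For large $\sigma\leq r/2$, it follows that $I(0,r,\sigma)=d$ and $M'=1+2\pi|d|$. Let $M(r)=1+\int_{B_r}D^2$.

If $d\notin\{0,\frac12,1\}$, then Lemma \ref{flux} gives
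\[
\tfrac12\leq C\big(rM(r)/\sigma^2+\sigma(1+|d|)/r\big).
\]
Choosing $\sigma$ as a small multiple of $r$, we find $M(r)\geq cr$ with $c>0$. The second claim follows from \eqref{Dprop} and \eqref{compare}.

Now let $d\in\{\frac12,1\}$. Fix a large $j_0$, and let $j_1\geq j_0$. Let $j'$ be the largest index in $[j_0,j_1]$ with $M(r_{j'})>r_{j'}^{1/32}$, and set $j'=j_0$ if there is none. In either case, \eqref{Dprop} gives $\int_{B_{2r_{j'}}}e\geq\pi Kd\log r_{j'}-C$, with $C$ independent of $j_1$. By Theorem \ref{key}, each annulus $B_{r_j}\setminus B_{r_j/2}$ with $j'+2\leq j\leq j_1$ adds at least $\pi Kd\log2-Cr_j^{-1/32}$. Summing and using \eqref{compare} proves the first claim.
\end{proof}

\subsection{Construction of the disclination}

\begin{prop}\label{exist}
There is a stationary solution $u$ of \eqref{SH}, bounded with all its derivatives, that is a point defect of index $1/2$ and satisfies parts 2 and 3 of Theorem \ref{Main1}. Moreover, there is a set $S\subset\Omega$ such that
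\begin{equation}\label{excess}
\int_{\R^2\setminus S}e<\infty,\qquad D\leq C|x|^{-7/8}\ \text{ and }\ |x\cdot n^\perp|\leq C|x|^{4/5}\ \text{ on }S,
\end{equation}
and there is a nonnegative $h\in L^1(\R^2)$ with
\begin{equation}\label{Dbound}
D^2\leq C(1+|x|)^{-7/4}+h .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: Pinned minimizers.} Let $R=r_{j_1+6}$ with $j_1$ large, and $\eps=R^{-1/2}$. By the direct method, the functional
\[
\int_{B_R}\Big(L(u)+\frac\eps2(u-u_0)^2\Big)
\]
has a minimizer $u_R$ in $u_0+H^2_0(B_R)$. It solves \eqref{SHg} in $B_R$ with $g=-\eps(u_R-u_0)$.

We test this equation with $\phi^8u_R$, where $\phi$ is a cutoff on a unit disk in $B_R$. The terms $\int\phi^8(|\Delta u_R|^2+\mu u_R^4)$ absorb all others up to a constant, by
\[
\int\phi^6|\nabla u_R|^2\leq\delta\int\phi^8|\Delta u_R|^2+C_\delta\int\phi^4u_R^2,\qquad \phi^4u_R^2\leq\delta\phi^8u_R^4+C_\delta ,
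\]
with $\delta$ small. Interior regularity then bounds all derivatives of $u_R$ on $B_{R-1}$, uniformly in $R$. We cut off $u_R$ in $B_{R-1}\setminus B_{R-2}$ and extend it by zero, so that the results of the previous sections apply with a constant $C_0$ independent of $R$. Since $\eps^2\leq\eps/2$, Proposition \ref{calib} and Lemma \ref{upper} give
\begin{equation}\label{budget}
\int_{B_{R-2}}\hat e\leq c_0\log R+C,\qquad \int_{B_{R-2}}(u_R-u_0)^2\leq CR^{1/2}\log R .
\end{equation}

\emph{Step 2: The largest scale.} Let $r=r_{j_1+1}=R/32$. By \eqref{budget} and \eqref{Dprop}, all $x\in B_r$ outside a set of area $\rmo(R^2)$ satisfy $D(x)\leq R^{-1/2}$ and $\|u_R-u_0\|_{L^2(B_1(x))}\leq R^{-1/2}$. If in addition $x_1>3$ and $|x|>r/2$, then $u_0(x+\cdot)$ is within $C/R$ of a stripe with normal $x/|x|$. At such points, $n=\pm x/|x|+\rmO(R^{-1/2})$ by Lemma \ref{phase}, so that $\zeta\psi=1$ for $\sigma=r^{3/4}$. Hence $\mmA\geq\pi\log2-\rmo(1)$, and Lemma \ref{flux} gives $I(0,r_{j_1+1})\geq\frac14$ for large $R$.

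\emph{Step 3: Descent through the scales.} Set $a_{j_1+1}=0$. We claim that there are $j_0$, independent of $R$, and points $a_i$, $j_0\leq i\leq j_1$, such that
\begin{equation}\label{induct}
|a_i-a_{i+1}|\leq r_i^{4/5},\qquad I(a_i,r_i)\geq\tfrac12-r_i^{-1/12},\qquad \int_{S(a_i,r_i)}e\geq c_0\log2-r_i^{-1/20}.
\end{equation}
Suppose that \eqref{induct} holds for all $i>j$, where $j\geq j_0$. For these $i$, we have $|a_i-a_{j+1}|\leq2r_i^{4/5}\leq r_i^{7/8}$ if $j_0$ is large. The set $S(a_i,r_i)$ therefore lies in the annulus $r_i/2<|x-a_{j+1}|<r_i$. These annuli are disjoint and contained in $B_{R-2}$. Subtracting the contributions of $i\geq j+4$ from \eqref{budget}, we find
\[
\int_{B_{8r_j}(a_{j+1})}\hat e\leq c_0\log r_j+C,
\]
with $C$ independent of $j$, $j_0$, and $R$. By \eqref{Dprop}, the energy hypothesis of Lemma \ref{center} holds at $a_{j+1}$ with $r=r_j$, for a constant $\Lambda$ that is also independent of $j$, $j_0$, and $R$. If $j_0$ is large enough in terms of this $\Lambda$, then Lemma \ref{center} and Theorem \ref{key} give \eqref{induct} for $i=j$. This proves the claim. The same subtraction shows that
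\[
\int_{B_{r_j}(a_{j_0})}\hat e\leq c_0\log r_j+C,\qquad j_0\leq j\leq j_1 .
\]

\emph{Step 4: The limit.} We have $|a_{j_0}|=\rmo(R)$. We move $a_{j_0}$ to the origin and let $R\to\infty$ along a subsequence, so that $u_R\to u$ in $C^\infty_{\rm loc}$ and each $a_j$ converges. We keep the notation $a_j$ for the limits, which satisfy $|a_j|\leq2r_j^{4/5}$. Since $\eps\to0$, the limit $u$ is an equilibrium of \eqref{SH} and has the minimizing property in Theorem \ref{Main1}.

The functions $D$ converge in $C^1_{\rm loc}$, and the phases converge in $C^2_{\rm loc}$ on $\Omega$, so that $J$ converges locally uniformly. Therefore
\[
\int_{B_{r_j}}e\leq c_0\log r_j+C,\qquad I(a_j,r_j)\geq\tfrac12-r_j^{-1/12},\qquad j\geq j_0 .
\]
Theorem \ref{key}, applied to $u$, shows that each of the sets $S(a_j,r_j)\subset B_{r_j}\setminus B_{r_j/2}$ carries energy at least $c_0\log2-Cr_j^{-1/20}$. Their union $S$ thus satisfies \eqref{excess}, and
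\begin{equation}\label{total}
\int_{B_r}e=c_0\log r+\rmO(1).
\end{equation}
With \eqref{compare}, this is part 3 of Theorem \ref{Main1}.

We have $e\leq CD^2\leq C|x|^{-7/4}$ on $S$. This gives \eqref{Dbound} with $h=\rme^{-|\cdot|}*(e\mathbf 1_{\R^2\setminus S})$. Since $h\to0$ at infinity, so does $D$, and $u$ is a point defect by Lemma \ref{rigid}. Its index $d$ satisfies
\[
I(a_j,r_j)=d\,\gamma(|a_j|/r_j^{3/4})+\rmo(1),
\]
so that $d\geq\frac12$. Theorem \ref{Main2} excludes $d>\frac12$.
\end{proof}

\subsection{The far field}

Let $u$ be the solution from Proposition \ref{exist}, and let $v=\rme^{2\rmi\beta}$. For a unit vector $\nu$, we write $n_\nu$ for the gradient of the distance to the half-line $\{-s\nu:s\geq0\}$. Thus $n_\nu=x/|x|$ for $x\cdot\nu\geq0$, and $n_\nu=\pm\nu^\perp$ otherwise. Its square $v_\nu$, as a complex number, is continuous on $\R^2\setminus\{0\}$.

\begin{lem}\label{blowdown}
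Every sequence $R_k\to\infty$ has a subsequence along which $v(R_k\cdot)$ converges weakly in $H^1_{\rm loc}(\R^2\setminus\{0\})$ to $v_\nu$, for some $\nu$.
\end{lem}

\begin{proof}
By \eqref{total}, the integrals of $e$ and $D^2$ over dyadic annuli are bounded. A subsequence of $v(R_k\cdot)$ therefore converges weakly and almost everywhere to some $v_\infty$.

Fix $l>0$. On the $l$-neighborhood of $S$, we have $v-\rme^{2\rmi\varphi}\to0$ at infinity, by \eqref{excess} and $\nabla\beta\to0$. Outside this neighborhood,
\[
D(x)^2\leq h(x)+\int_{|x'|>l}\rme^{-|x'|}e(x-x')\,\rmd x' .
\]
By \eqref{total}, the integral of the right-hand side over $B_{2r}\setminus B_r$ is at most $\rmo(1)+C\rme^{-l/2}$ as $r\to\infty$. Since $l$ is arbitrary, we conclude that $(v_\infty-\rme^{2\rmi\varphi})\nabla v_\infty=0$.

On the set where $v_\infty=\rme^{2\rmi\varphi}$, the gradients of these two functions agree almost everywhere. Hence $v_\infty$ is independent of $t$. We may write $v_\infty=\rme^{2\rmi(\varphi-b(\varphi))}$ with $b$ absolutely continuous, where $b'=1$ on $\{b\notin\pi\Z\}$ and $b'=0$ almost everywhere else. The degree of $v$ on large circles is $1$. It passes to the limit, being the average of $-\rmi\bar v\,\partial_\varphi v$ over an annulus. Thus $b$ increases by $\pi$ in one turn, and $\{b\notin\pi\Z\}$ is a single arc of length $\pi$. This says that $v_\infty=v_\nu$.
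\end{proof}

To obtain uniform convergence and a unique axis, we follow the normal lines to infinity.

\begin{lem}\label{rays}
Let $|x_k|\to\infty$, and choose signs so that $x_k\cdot n(x_k)\geq0$. Suppose that $n(x_k)\to n_*$, that $R_k\geq|x_k|$, that $x_k/R_k\to\bar x$, and that $v(R_k\cdot)\rightharpoonup v_\nu$. Then $n_\nu(\bar x+sn_*)=\pm n_*$ for all $s>0$.
\end{lem}

\begin{proof}
Write $n_k=n(x_k)$. Points of $B_{3+s/2}(x_k+sn_k)$ satisfy $|x|\geq(|x_k|+s)/6$ for large $k$ and $s\geq0$. The union $\mmC_k$ of these disks is convex and avoids the defect set. We choose on $\mmC_k$ the branch of the gradient field $m$ with $m(x_k)\cdot n_k>0$.

Let $\phi$ be a mollifier supported in $B_1$, and set $\phi_w=w^{-2}\phi(\cdot/w)$ and $m_w=\phi_w*m$. Consider the curve
\[
\dot x=m_{w(s)}(x),\qquad x(0)=x_k,\qquad w(s)=\sqrt{1+s}.
\]
We have $\dot x(0)=n_k+\rmo(1)$ as $k\to\infty$. As long as $|\dot x-n_k|\leq\frac14$, the disk $B_{w(s)}(x(s))$ lies in $\mmC_k$. Let $E(s)$ be the integral of $D^2$ over this disk. Since $\nabla m_w$ is symmetric,
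\[
\ddot x=\tfrac12\nabla|m_w|^2+\dot w\,\partial_wm_w .
\]
Using $\int\nabla\phi_w=0$, we can write
\[
\nabla|m_w|^2(x)=\int\nabla\phi_w(x-x')\big(|m(x')|^2-1-|m(x')-m_w(x)|^2\big)\,\rmd x' .
\]
Moreover, $|\partial_wm_w|\leq Cw^{-2}\int_{B_w(x)}|\nabla m|$. Lemma \ref{phase} and the Poincar\'e inequality therefore give
\[
|\ddot x|\leq C\big(E/w+\sqrt E/w^2\big).
\]
If the disks at times $s$ and $s'$ intersect, then $\frac34|s-s'|\leq w(s)+w(s')$, that is, $|w(s)-w(s')|\leq\frac43$. The times at which a given point is covered thus satisfy $\int\rmd s/w\leq\frac83$. By \eqref{Dbound},
\[
\int\frac Ew\,\rmd s\leq C\int_{\mmC_k}h+C\int_0^\infty w(s)\,(|x_k|+s)^{-7/4}\,\rmd s=\rmo(1).
\]
Since $w^{-3}$ is integrable, the Cauchy-Schwarz inequality gives $\int|\ddot x|\,\rmd s=\rmo(1)$. By continuity, the curve exists for all $s\geq0$, and $\sup_s|\dot x-n_*|\to0$ as $k\to\infty$.

Now fix $0<s_1<s_2$. Along a subsequence, $m(R_k\cdot)$ converges weakly in $H^1$ to $\pm n_\nu$ in a neighborhood of the segment $\bar x+[s_1,s_2]n_*$. The curves
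\[
s\mapsto\big(x(R_ks)-w(R_ks)x'\big)/R_k,\qquad |x'|\leq1,
\]
converge to this segment in $C^1$, uniformly in $x'$. The trace on the segment is a compact map from $H^1$ to $L^2$, and traces on graphs at distance $\delta$ from it differ by $\rmO(\sqrt\delta)$ in $L^2$. The traces of $m(R_k\cdot)$ on these curves therefore converge to $\pm n_\nu(\bar x+sn_*)$. Averaging against $\phi(x')$, we see that $\dot x(R_ks)$ has the same limit, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
In view of Proposition \ref{exist}, it remains to construct $\Phi$. Suppose that $v(R_k\cdot)\rightharpoonup v_\nu$. We apply Lemma \ref{rays} to subsequences of points with $|x_k|=R_k$ and let $s\to0$. This shows that $v(R_k\cdot)\to v_\nu$ uniformly on the unit circle.

Let $v_{\nu'}$ be the limit along another sequence $R_k'$. After passing to a subsequence, we may assume that $R'_k/R_k\to\infty$. For a unit vector $x_*$ with $x_*\cdot\nu>0$, the points $x_k=R_kx_*$ satisfy $n(x_k)\to x_*$. Lemma \ref{rays}, applied with the scales $R_k'$ and $\bar x=0$, gives $n_{\nu'}(x_*)=\pm x_*$, and hence $x_*\cdot\nu'\geq0$. Since $x_*$ is arbitrary in an open half circle, $\nu'=\nu$.

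By Lemma \ref{blowdown}, we conclude that $v-v_\nu\to0$ uniformly as $|x|\to\infty$. We rotate $u$ so that $\nu=(1,0)$. For large $r_0$, the set $\{|x|>r_0\}\setminus\Sigma$ is simply connected and avoids the defect set. On it, a branch of $\theta$ lifts to a smooth real function $\Phi$, and we choose the sign so that $\nabla\Phi\cdot\nabla d_\Sigma>0$. Since $D\to0$, Lemma \ref{phase} gives $u-U(\Phi)\to0$ and $\nabla\Phi-\nabla d_\Sigma\to0$.
\end{proof}

\section{Appendix}

We construct the stripes and prove Proposition \ref{calib}. Here, constants are independent of $\mu$, and expansions in $\mu$ of periodic functions hold in every $C^j$-norm with respect to $\vartheta=ks$.

\paragraph{The stripes.}
We seek $U=a\cos\vartheta+\mu U_1(\vartheta)$ and $k^2=1+\mu k_1$, where $U_1$ contains only the modes $\cos j\vartheta$ with odd $j\geq3$. Let $\Pi$ be the projection onto these modes. After division by $\mu$, the equation and the second condition in \eqref{zigzag} become
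\begin{gather*}
(1+k^2\partial_\vartheta^2)^2U_1=\Pi(U-U^3),\qquad \mu k_1^2a=2\langle(U-U^3)\cos\vartheta\rangle,\\
\tfrac12k_1a^2+\mu\big\langle\partial_\vartheta^2U_1\,(1+k^2\partial_\vartheta^2)U_1\big\rangle=0 .
\end{gather*}
At $\mu=0$, this system has the solution $a=a_0=\sqrt{4/3}$, $U_1=-a_0^3\cos(3\vartheta)/256$, $k_1=0$. The linearization there is triangular and invertible. The Implicit Function Theorem gives a smooth branch, with
\[
Y:=U''+U=\frac{\mu a_0^3}{32}\cos3\vartheta+\rmO(\mu^2),\qquad e_*=-\frac\mu6+\rmO(\mu^2),\qquad Y''+Y+\mu W'(U)=0 .
\]
Dividing by powers of $U'$, when the quotient is smooth, preserves such expansions. So does passing from even periodic functions to functions of $U\in[-A,A]$. We extend remainders to functions supported in $[-2,2]$, with the same bounds \cite{Seeley}. In this way we obtain $q_*(u)=\frac23-\frac12u^2+\rmO(\mu)$ on $\R$.

Let $\Gamma=\{(u,q_*(u)):|u|\leq A\}$ be the orbit of the stripes. For $q\geq0$ and $|u|>A$, we have $z\geq q+c(|u|-A)$ with $c>0$. Hence
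\begin{equation}\label{distG}
\dist\big((u,q),\Gamma\big)\leq C|z|\qquad\text{for all }u\in\R,\ q\geq0 .
\end{equation}

\paragraph{An identity.}
Let $F$ and $P/q$ be smooth, and set
\begin{align*}
G&=F+2qF_q, & N&=F_q-P_u+(u-G)H,\\
H&=P_q+P/q, & T&=\mu W-e_*-2qF_u+uG-\tfrac12G^2 .
\end{align*}
In two dimensions, we have $\dv y=2\det\nabla^2u$, $\nabla q=\Delta u\,\nabla u-y$, and $\nabla q\cdot y=2q\det\nabla^2u$. These relations give
\begin{equation}\label{divF}
\dv\mmF=2qF_u+G\Delta u+(P_u-F_q)\,y\cdot\nabla u+2qH\det\nabla^2u
\end{equation}
and $2q\det\nabla^2u=\Delta u\,y\cdot\nabla u-|y|^2$. Completing a square, we find
\begin{equation}\label{squares}
e=\tfrac12\big(\Delta u+u-G-H\,y\cdot\nabla u\big)^2+H|y|^2-\tfrac12H^2(y\cdot\nabla u)^2+N\,y\cdot\nabla u+T .
\end{equation}

\paragraph{Values on the orbit.}
Let $Z(s)=\int_0^sU'Y'$ and $Z_1(s)=\int_0^sZ$. The function $U'Y'$ is even and $\ell/2$-periodic, and has mean zero by \eqref{zigzag}. Hence $Z$ is odd, $Z_1$ is even, and both are $\ell/2$-periodic. They vanish to third and fourth order, respectively, at the zeros of $U'$. We may therefore prescribe, on $\Gamma$, the smooth functions of $u=U(s)$
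\begin{equation}\label{data}
F=Y-\frac{2Z}{U'},\qquad F_q=\frac{2Z}{U'^3},\qquad \frac Pq=\frac{4Z_1}{U'^4}.
\end{equation}
We claim that this implies
\begin{equation}\label{contact}
G=Y,\qquad N=0,\qquad T=0,\qquad \nabla_{u,q}T=0\qquad\text{on }\Gamma .
\end{equation}
The first relation is immediate, and gives $u-G=-U''$. Differentiating $U'^2P=2Z_1$ along $\Gamma$ yields $U'^3(P_u+U''H)=2Z$, which is $N=0$. Differentiating $F$ along $\Gamma$ yields $U'F_u=-Y'$, so that
\[
T=\mu W(U)-e_*+U'Y'+UY-\tfrac12Y^2 .
\]
The derivative of this expression is $U'(\mu W'(U)+Y''+Y)=0$. Its mean vanishes, since $\langle U'Y'\rangle=0$ and $\langle UY\rangle=\langle Y^2\rangle$. Thus $T=0$ on $\Gamma$. Finally, $T_q=-F_u-G_u-U''G_q$ on $\Gamma$, so that $U'T_q=Y'-\frac{\rmd}{\rmd s}G=0$. Then $T_u=0$ as well, and \eqref{contact} extends to the endpoints of $\Gamma$ by continuity.

Since $Z=\frac3{32}\mu a_0^4\sin^3\vartheta\cos\vartheta+\rmO(\mu^2)$, the three functions in \eqref{data} are, up to $\rmO(\mu^2)$,
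\begin{equation}\label{leading}
\mu\Big(\frac u8-\frac{u^3}{16}\Big),\qquad -\frac{3\mu u}{16},\qquad \frac{3\mu}{32}.
\end{equation}

\paragraph{Choice of $F$ and $P$.}
Let $h(q)$ be smooth and concave on $[0,\infty)$, with $h'>0$, $h<1$, and $h=3q/16$ on $[0,3]$. Define $f(u)$ by $f(0)=0$ and $f'=\chi(u/7)(\frac14-\frac{15}{32}u^2)$, and set
\[
F^0=f(u)-uh(q),\qquad P^0=\frac1q\int_0^q\tilde q\,h'(\tilde q)\,\rmd\tilde q .
\]
On the parabola $q=\frac23-\frac12u^2$, the functions $\mu F^0$, $\mu F^0_q$, and $\mu P^0/q$ take the values \eqref{leading}. We can therefore achieve \eqref{data} with
\[
F=\mu F^0+\chi(q)\big(f_0(u)+f_1(u)z\big),\qquad P=\mu P^0+\chi(q)f_2(u)\,q,
\]
where the $f_i$ are supported in $[-2,2]$ and are $\rmO(\mu^2)$ in every $C^j$-norm. The coefficient of $\mu$ in $H$ is $h'$, that in $N$ vanishes, and that in $T$ is
\[
T^0=W+\tfrac16+uf+2q(h-f')-u^2(h+2qh').
\]

\paragraph{Positivity.}
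On the rectangle $\mathcal R=[-7,7]\times[0,3]$, a direct computation gives
\[
T^0=\tfrac38\big(q+\tfrac12u^2-\tfrac23\big)^2 .
\]
Thus $N$, $H-\frac3{16}\mu$, and $T-\frac38\mu z^2$ are $\rmO(\mu^2)$ in $C^2(\mathcal R)$. By \eqref{contact} and \eqref{distG}, we obtain
\[
|N|\leq C\mu^2|z|,\qquad T\geq\tfrac14\mu z^2,\qquad 2qN^2/H\leq C\mu^3z^2\qquad\text{on }\mathcal R .
\]
Outside $\mathcal R$, we use $h+2qh'\leq3h\leq\min(3,9q/16)$. For $|u|\leq7$ and $q\geq3$, we have $h\geq9/16$, and hence $T^0\geq\frac58q+\frac38qu^2\geq1+u^2$. For $|u|\geq7$, we have $f'\leq0$ and $uf\geq\frac14u^2-\frac5{32}u^4$, and hence $T^0\geq\frac3{32}(u^2-\frac43)^2-3u^2\geq1+u^2$. Since $H=\mu h'>0$, $N=-GH$, and $|G|\leq C\mu|u|$ outside $\mathcal R$, it follows that
\[
T\geq\tfrac12\mu(1+u^2),\qquad 2qN^2/H\leq C\mu^3u^2\qquad\text{outside }\mathcal R .
\]
Everywhere, we have $H>0$, $qH\leq C\mu$, and $|N\,y\cdot\nabla u|\leq\frac14H|y|^2+2qN^2/H$. For small $\mu$, the identity \eqref{squares} therefore gives
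\[
e\geq\tfrac12\big(\Delta u+u-G-H\,y\cdot\nabla u\big)^2+\tfrac12H|y|^2+\tfrac12T\geq0 .
\]

\paragraph{Conclusion of the proof.}
In \eqref{divF}, the coefficient of $\det\nabla^2u$ is bounded. The other terms are at most linear in $\nabla^2u$, with coefficients of polynomial growth in $(u,\nabla u)$. Hence $\int_{B_R}\dv\mmF$ is continuous on $H^2(B_R)$, and part 1 of Proposition \ref{calib} follows by density of $C_0^\infty(B_R)$ in $H^2_0(B_R)$.

Next, $\Delta u+u-G=\omega+(q_*'(u)+u-G)$, and the last bracket vanishes on $\Gamma$. By \eqref{contact} and \eqref{distG}, this bracket and $N$ are $\rmO(|z|)$ on bounded sets, and $T=\rmO(z^2)$. Together with the lower bound on $e$, this proves part 2, where $F_*$ is a smooth extension of $F|_\Gamma$.

Finally, we expand \eqref{squares} at the point $(U(s),\frac12U'(s)^2)\in\Gamma$. Using \eqref{contact}, we obtain $e=\frac12Q_s(z,\omega,y\cdot n)+H(y\cdot n^\perp)^2+\rmO(\delta^3)$, with
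\[
Q_s(\xi_1,\xi_2,\xi_3)=(\xi_2-G_q\xi_1-HU'\xi_3)^2+(2H-H^2U'^2)\xi_3^2+2N_qU'\xi_1\xi_3+T_{qq}\xi_1^2
\]
and all coefficients evaluated at that point. This form has the stated symmetry. It is positive definite, since $H=\frac3{16}\mu+\rmO(\mu^2)$, $T_{qq}=\frac34\mu+\rmO(\mu^2)$, and $N_q=\rmO(\mu^2)$. This proves part 3. \qed

\end{document}
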